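\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{claim}{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Positive exponents and Latt\`es maps]{Positive Lyapunov exponents force Latt\`es maps in uniformly quasiregular dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-injective uniformly quasiregular self-map of a closed manifold of dimension at least three is a Latt\`es map as soon as its upper Lyapunov exponent is positive on a set of positive volume. For all other such maps, almost every orbit separates from its neighbours at a subexponential rate, and every absolutely continuous invariant probability measure has entropy zero. Thus the abundant chaotic rational maps found by Rees have no counterpart in higher dimensions.

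This establishes a conjecture of Martin and Mayer in the case of exponential expansion, without any assumption on the branch set. We do not decide the conjecture in the remaining, subexponential, case.
\end{abstract}

\maketitle

\section{Introduction}

A rational map of the Riemann sphere can be chaotic in a way that is visible to Lebesgue measure: it may preserve a probability measure equivalent to area, and have positive Lyapunov exponent almost everywhere. The classical examples are the \emph{Latt\`es maps}, which are quotients of affine maps of a torus. They are far from being the only ones. Rees \cite{Rees} showed that, in each degree, maps with an ergodic invariant measure equivalent to area fill a set of positive measure in parameter space.

In higher dimensions the role of rational maps is played by the \emph{uniformly quasiregular maps} of Iwaniec and Martin \cite{IM}. Latt\`es maps exist in this setting too \cite{Mayer97}. Martin and Mayer \cite[Conjecture 1.4]{MM} conjectured that they are the only uniformly quasiregular maps of $S^n$, $n\geq 3$, whose Julia sets have positive volume. This is the analogue of the conjecture on invariant line fields. They proved it under the assumption that the \emph{conical} points have positive volume \cite[Theorem 1.3]{MM}; these are the points at which suitably rescaled iterates converge to a non-constant map. Ha\"issinsky and Pilgrim \cite[Theorem 4.4.4]{HP} deduced that coarse expanding conformal maps, whose iterates have uniformly bounded local degrees, are Latt\`es maps. Li, Pankka and Zheng \cite{LPZ} reached the same conclusion for expanding uniformly quasiregular maps with a cellular structure.

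These theorems leave a basic question unanswered. Suppose that a non-injective uniformly quasiregular map of $S^3$ preserves a probability measure equivalent to volume, or that its derivative grows exponentially at almost every point. Must it be a Latt\`es map, or are there examples like those of Rees? In the plane, one passes from exponential growth to conical points by using the Koebe theorem and the fact that there are only finitely many critical points; compare \cite{GPR}. Neither tool is available here. The derivative is merely measurable, the branch set may have codimension two, and its forward images may be dense.

We show that there are no such examples, on the sphere or on any other closed manifold. The proof combines three ingredients:
\begin{enumerate}
\item an estimate, uniform over all iterates and all scales, that compares the energy of an iterate with the equilibrium measure;
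\item a magnification of the invariant conformal structure at a point of approximate continuity;
\item the periodicity of the resulting limit under deck transformations.
\end{enumerate}

\subsection*{Statement of results}

Throughout, $M$ is a closed, connected, oriented Riemannian manifold of dimension $n\geq3$. The map $f\colon M\to M$ is uniformly quasiregular of degree $d\geq2$, and $J(f)$ is its Julia set. ``Almost every'' refers to volume.

\begin{defn}[Latt\`es maps]
We call $f$ a \emph{Latt\`es map} if there are a discrete cocompact group $\Gamma$ of isometries of $\R^n$, a quasiregular map $\Phi\colon\R^n\to M$ whose fibres are the orbits of $\Gamma$, and an expanding similarity $A$ of $\R^n$ such that $f\circ\Phi=\Phi\circ A$.
\end{defn}

Such maps are also called \emph{chaotic} Latt\`es maps. The \emph{upper Lyapunov exponent} of $f$ is defined at almost every point by
\[ \chi^+(x):=\limsup_{k\to\infty}\frac1k\log\|Df^k(x)\|. \]

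\begin{thm}[Positive exponents]\label{thm:exponent}
If $\chi^+>0$ on a set of positive volume, then $f$ is a Latt\`es map.
\end{thm}

Note that growth is required only along a sequence of times, which may be arbitrarily sparse and may depend on the point. There is a companion statement that does not involve derivatives.

\begin{thm}[Slow separation of orbits]\label{thm:slow}
Suppose that $f$ is not a Latt\`es map. Then almost every $x\in M$ has the following property. For all $\eps,\chi>0$ and all sufficiently large $k$,
\begin{equation}\label{eqn:slow}
 \diam f^j\bigl(B(x,e^{-\chi k})\bigr)\leq\eps\qquad\text{for }0\leq j\leq k.
\end{equation}
\end{thm}

\begin{cor}[Absolutely continuous invariant measures]\label{cor:acip}
Suppose that $f$ is not a Latt\`es map. Then every absolutely continuous $f$-invariant probability measure has entropy zero. In particular, no invariant probability measure is equivalent to the volume on $M$, or to its restriction to $J(f)$.
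\end{cor}

The next consequence covers the analogues of topological Collet--Eckmann maps. In contrast to \cite{HP}, the degrees of the pullbacks need not be bounded.

\begin{cor}[Exponentially shrinking pullbacks]\label{cor:tce}
Suppose there are $C,\delta>0$ and $\lambda>1$ such that, for all $y\in J(f)$ and $k\geq0$, every component of $f^{-k}(B(y,\delta))$ has diameter at most $C\lambda^{-k}$. Then either $J(f)$ has zero volume or $f$ is a Latt\`es map.
\end{cor}

Conversely, a Latt\`es map has positive exponent almost everywhere and preserves a probability measure equivalent to volume (see Section~\ref{sec:proofs}). So Theorems~\ref{thm:exponent} and~\ref{thm:slow} and Corollary~\ref{cor:acip} each characterise Latt\`es maps. By Rees's theorem, all three fail for $n=2$.

\subsection*{Strategy of the proof}

The proof resembles an argument of Rempe-Gillen and van Strien \cite[Section 6]{RvS}. They exclude invariant line fields for certain entire functions on a set of points that are \emph{not} conical. They choose a point at which the line field is approximately continuous, and magnify by iterates whose degrees are not assumed to be bounded. In the magnified coordinate the field is almost constant. This is then played against the periodicity that invariance imposes on it.

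We magnify the conformal structure preserved by $f$. In \cite{RvS}, the scale of magnification is found using logarithmic coordinates and the Koebe theorem. We find it using the equilibrium measure $\mu$ of $f$: the iterate $f^k$ is examined on a ball of mass comparable to $d^{-k}$. In our setting periodicity does not give a contradiction, but produces the group $\Gamma$. The outcome is the following statement, from which we deduce the others.

\begin{thm}[Failure of doubling]\label{thm:doubling}
Suppose that $f$ is not a Latt\`es map. Then, for almost every $x\in J(f)$,
\[ \lim_{r\to0}\frac{\mu(B(x,r))}{\mu(B(x,2r))}=0. \]
\end{thm}

Several steps have precedents. Straightening an invariant conformal structure at a point of approximate continuity goes back to Tukia \cite{Tukia}. The passage from a flat limit to a Latt\`es map follows Martin and Mayer \cite{MM}; we give the details because we work on an arbitrary manifold. Rescaling according to the degree is used in the holomorphic rigidity theorems of Mayer \cite{Mayer02} and of Berteloot and Dupont \cite{BD}. For rational maps, Rivera-Letelier \cite{RL} related doubling and lower bounds for $\mu$ to non-uniform hyperbolicity. What is new here is the use of $\mu$ to control the iterates at points that are typical for \emph{volume}, with respect to which $\mu$ may well be singular.

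\subsection*{Further directions}

We fall short of deciding the conjecture of Martin and Mayer. Our results show that a Julia set of positive volume, for a map that is not Latt\`es, must consist almost entirely of points satisfying \eqref{eqn:slow}. They do not say whether such a Julia set exists. Nor do they exclude absolutely continuous invariant measures of entropy zero on the Julia set.

\section{Preparatory definitions and remarks}\label{sec:prep}

\subsection*{Organisation of the paper}
This section lists the known results that we use. In Section~\ref{sec:energy} we show that the equilibrium measure controls the iterates at every scale. In Section~\ref{sec:magnify} we magnify the invariant conformal structure, and in Section~\ref{sec:periodic} we show that a flat limit forces $f$ to be a Latt\`es map. The results of the introduction are deduced in Section~\ref{sec:proofs}.

\subsection*{Definitions}
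We rescale the metric so that $\vol(M)=1$, and write $\omega$ for the volume form. Integrals without a specified measure are taken with respect to volume. Fix $r_0>0$ such that each exponential map $\exp_x$ is $2$-bi-Lipschitz on the ball of radius $2r_0$. The letter $C$ denotes constants that may change from line to line.

A continuous map $g\in W^{1,n}_{\mathrm{loc}}$ between oriented Riemannian $n$-manifolds is \emph{$K$-quasiregular} if $\|Dg\|^n\leq K\Jac g$ almost everywhere. We call $\int_U\Jac g$ the \emph{energy} of $g$ on $U$. The \emph{branch set} $B_g$ consists of the points where $g$ is not locally injective. To say that $f$ is uniformly quasiregular means that all iterates $f^k$ are $K$-quasiregular for a single $K$, which we now fix. The Julia set is the set of points near which the iterates do not form a normal family. It is closed and completely invariant.

\subsection*{Quasiregular maps}
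For the first four facts below, see \cite{Rickman} and \cite{IMbook}.
\begin{enumerate}
\item[(Q1)] A non-constant quasiregular map $g$ is open, discrete and sense-preserving, and $\Jac g>0$ almost everywhere. Images and preimages of null sets are null, and the change of variables formula holds. The set $B_g$ is closed and has topological dimension at most $n-2$. Both $B_g$ and $g(B_g)$ are null.
\item[(Q2)] A locally uniform limit of $K$-quasiregular maps is $K$-quasiregular or constant, and the Jacobians converge weakly as measures.
\item[(Q3)] (Liouville's theorem.) Since $n\geq3$, a non-constant $1$-quasiregular map from a domain in $\R^n$ to $\R^n$ is the restriction of a M\"obius transformation.
\item[(Q4)] If $g$ is $K$-quasiregular and has local index $i$ at $p$, then $\dist(g(y),g(p))\leq C\dist(y,p)^\alpha$ near $p$. Here $\alpha=(i/K')^{1/(n-1)}$, and $K'$ depends only on $K$ and $n$.
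\item[(Q5)] (Picard's theorem \cite{HR}.) A non-constant quasiregular map $\R^n\to M$ omits only finitely many points.
\item[(Q6)] (Zalcman's lemma \cite{Miniowitz}; for closed manifolds see \cite{BH,Kangaslampi}.) Suppose that a family of $K$-quasiregular maps from a domain $\Omega\subset\R^n$ to $M$ is not normal. Then there are maps $g_j$ in the family, points $y_j\to y_\infty\in\Omega$ and radii $\rho_j\to0$ such that $g_j(y_j+\rho_jy)$ converges locally uniformly on $\R^n$ to a non-constant map.
\end{enumerate}

\subsection*{The equilibrium measure}
Okuyama and Pankka \cite{OP} proved that the probability measures $d^{-k}(\Jac f^k)\vol$ converge weakly to a measure $\mu$, the \emph{equilibrium measure}, and that the support of $\mu$ is $J(f)$.

\subsection*{The invariant conformal structure}
By \cite[Theorem 5.1]{IM} (see also \cite[Section 4]{Kangasniemi}), there is a measurable family $G$ of inner products $G_x$ on $T_xM$ with the following properties. It is uniformly comparable to the Riemannian metric, it has the same volume form, and $Df(x)$ is a similarity from $G_x$ to $G_{f(x)}$ for almost every $x$.

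Let $\phi$ be a non-constant quasiregular map from a domain in $\R^n$ to $M$. We write $H_\phi(y)\geq1$ for the ratio of the largest to the smallest stretching of $D\phi(y)$, measured from the Euclidean metric to $G_{\phi(y)}$. We call $\phi$ \emph{$G$-conformal} if $H_\phi=1$ almost everywhere. By invariance of $G$,
\begin{equation}\label{eqn:H}
 H_{f^k\circ\phi}=H_\phi\quad\text{almost everywhere, for all }k\geq0.
\end{equation}
A bound on $H_\phi$ gives a bound on the constant of quasiregularity of $\phi$.

\section{Energy and the equilibrium measure}\label{sec:energy}

For a Lipschitz function $\eta\geq0$ on $M$, set
\[ e_k(\eta):=\Bigl(\int_M\eta^n\Jac f^k\Bigr)^{1/n}. \]
The following estimate is in the spirit of the equidistribution theorem of Mattila and Rickman \cite{MR} and of the construction of $\mu$ in \cite{OP}. Its important feature is that the error term is independent of $k$ and invariant under scaling.

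\begin{prop}[Energy estimate]\label{prop:energy}
There is $C_0>0$ such that, for all $k\geq0$ and all Lipschitz $\eta\geq0$,
\begin{equation}\label{eqn:energy}
 \Bigl|\,e_k(\eta)-\Bigl(d^k\int\eta^n\,\dd\mu\Bigr)^{1/n}\Bigr|\leq C_0\|\nabla\eta\|_{L^n}.
\end{equation}
\end{prop}

\begin{proof}
Choose a smooth map $f_0$ with $\dist(f,f_0)<r_0/2$ everywhere; then $\deg f_0=d$. The open set
\[ N:=\{(u,v)\in M\times M:\dist(u,f_0(v))<r_0\} \]
deformation retracts onto the copy $\{(f_0(v),v)\}$ of $M$. Let $\pi_1,\pi_2$ be the two projections. The closed form $\pi_1^*\omega-d\cdot\pi_2^*\omega$ has integral zero over this copy. Hence it equals $\dd\theta$ for a smooth $(n-1)$-form $\theta$ on $N$.

The map $F:=(f^{k+1},f^k)$ is continuous and belongs to $W^{1,n}$. Approximating it by smooth maps, we see that
\[ \dd(F^*\theta)=(\Jac f^{k+1}-d\cdot\Jac f^k)\,\omega \]
in the weak sense. Moreover $F$ takes values in $\{(f(v),v):v\in M\}$, a compact subset of $N$ that does not depend on $k$. So
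\[ |F^*\theta|\leq C\bigl(\|Df^{k+1}\|+\|Df^k\|\bigr)^{n-1}\leq C\bigl(\Jac f^{k+1}+d\cdot\Jac f^k\bigr)^{(n-1)/n}, \]
with $C$ independent of $k$.

Put $a:=e_{k+1}(\eta)$ and $b:=d^{1/n}e_k(\eta)$. Integration by parts and H\"older's inequality give
\[ |a^n-b^n|\leq n\int\eta^{n-1}|\nabla\eta|\,|F^*\theta|\leq C\|\nabla\eta\|_{L^n}\max(a,b)^{n-1}. \]
Since $|a^n-b^n|\geq|a-b|\max(a,b)^{n-1}$, we obtain $|a-b|\leq C\|\nabla\eta\|_{L^n}$. That is,
\[ \bigl|d^{-(k+1)/n}e_{k+1}(\eta)-d^{-k/n}e_k(\eta)\bigr|\leq Cd^{-(k+1)/n}\|\nabla\eta\|_{L^n}. \]
By the definition of $\mu$, the sequence $d^{-k/n}e_k(\eta)$ tends to $(\int\eta^n\,\dd\mu)^{1/n}$. Summing the geometric series proves \eqref{eqn:energy}.
\end{proof}

We also need the standard fact that maps of small energy are equicontinuous.

\begin{lem}[Small energy]\label{lem:small}
For every $\eps>0$ there is $s\in(0,1)$ with the following property. If $r\leq r_0$ and $g\colon B(x,r)\to M$ is $K$-quasiregular with energy at most $1/2$, then $\diam g(B(x,sr))\leq\eps$.
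\end{lem}

\begin{proof}
We may assume that $g$ is non-constant. We may also assume that $\eps$ is so small that every closed ball of radius $\eps/2$ in $M$ has a connected complement of volume greater than $1/2$.

The Sobolev inequality on spheres (Gehring's oscillation lemma) gives
\[ \int_{sr}^r\bigl(\diam g(\partial B(x,t))\bigr)^n\,\frac{\dd t}{t}\leq C\int_{B(x,r)}\|Dg\|^n\leq CK. \]
So, if $s$ is small enough, there is $t\in(sr,r)$ such that $g(\partial B(x,t))$ lies in a closed ball $\beta$ of radius $\eps/2$. As $g$ is open, $g(B(x,t))\setminus\beta$ is both open and closed in $M\setminus\beta$. Its volume is at most $1/2$, so it is empty.
\end{proof}

\begin{prop}[Mass controls the iterates]\label{prop:mass}
\leavevmode
\begin{enumerate}
\item[(a)] There is $\sigma\in(0,1)$ such that, for all $x\in M$, $r\leq r_0$ and $k\geq0$,
\[ \Bigl(\int_{B(x,\sigma r)}\Jac f^k\Bigr)^{1/n}\leq\bigl(d^k\mu(B(x,r))\bigr)^{1/n}+\frac14. \]
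\item[(b)] For all $L,\eps>0$ there is $s\in(0,1)$ with the following property. If $r\leq r_0$ and $d^k\mu(B(x,r))\leq L$, then
\[ \diam f^j(B(x,sr))\leq\eps\qquad\text{for }0\leq j\leq k. \]
\end{enumerate}
\end{prop}

\begin{proof}
Consider the function
\[ \eta(y):=\min\Bigl\{1,\frac{\log^+(r/\dist(x,y))}{\log(1/\sigma)}\Bigr\}. \]
It equals $1$ on $B(x,\sigma r)$ and vanishes outside $B(x,r)$, and $\|\nabla\eta\|_{L^n}^n\leq C(\log(1/\sigma))^{1-n}$. Choose $\sigma$ so small that $C_0\|\nabla\eta\|_{L^n}\leq1/4$. Then (a) follows from \eqref{eqn:energy}.

For (b), fix $m$ with $Ld^{-m}\leq4^{-n}$. Choose $\eps'>0$ such that each of $f^0,\dots,f^m$ maps sets of diameter at most $\eps'$ to sets of diameter at most $\eps$. If $0\leq i\leq k-m$, then by (a) the energy of $f^i$ on $B(x,\sigma r)$ is at most $2^{-n}$. By Lemma~\ref{lem:small}, there is $s$, depending only on $\eps'$, such that
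\[ \diam f^i(B(x,sr))\leq\eps' \]
for these $i$. After decreasing $s$, this holds for $i=0$ even when $k<m$. Every $j\leq k$ is of the form $i+l$ with $0\leq i\leq\max(0,k-m)$ and $0\leq l\leq m$, so (b) follows.
\end{proof}

\section{Magnifying the invariant conformal structure}\label{sec:magnify}

Since $G$ is only measurable, it is not immediate that limits of almost $G$-conformal maps are $G$-conformal. This is a version of a well-known approximation lemma; compare \cite{Tukia,MM}.

\begin{lem}[Limits of almost conformal maps]\label{lem:limit}
Let $\Omega\subset\R^n$ be a domain, and let $\phi_j\colon\Omega\to M$ be non-constant quasiregular maps that converge locally uniformly to a non-constant map $\phi$. Suppose that the functions $H_{\phi_j}$ are uniformly bounded and tend to $1$ in measure on compact sets. Then $\phi$ is $G$-conformal.
\end{lem}

\begin{proof}
By (Q2), $\phi$ is quasiregular. By (Q1), it suffices to work near a point $a\notin B_\phi$. Take a ball $\beta\ni a$ with $\overline\beta\subset\Omega$ such that $\phi$ is injective on $\overline\beta$. Take a small ball $D$ around $\phi(a)$ whose closure lies in $\phi(\beta)$.

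For large $j$, the degree of $\phi_j|_\beta$ over each point of $D$ is $1$. All local indices are positive, so each point of $D$ has exactly one preimage in $\beta$. Thus there are inverse branches $\psi_j\colon D\to\beta$. They are uniformly quasiconformal and converge uniformly to $\psi:=(\phi|_\beta)^{-1}$. Their energies are at most the volume of $\beta$, so they also converge weakly in $W^{1,n}(D)$.

Let $\|\cdot\|_G$ denote the operator norm from $G$ to the Euclidean metric. Then
\[ \|D\psi_j\|_G^n\leq(H_{\phi_j}\circ\psi_j)^n\Jac\psi_j. \]
If $u\geq0$ is continuous with compact support in $D$, a change of variables gives
\[ \int_Du\,\|D\psi_j\|_G^n\leq\int_\beta(u\circ\phi_j)\,H_{\phi_j}^n\longrightarrow\int_\beta u\circ\phi=\int_Du\,\Jac\psi. \]
The left-hand side is a convex continuous functional of $\psi_j\in W^{1,n}(D)$, and hence is weakly lower semicontinuous. It follows that $\|D\psi\|_G^n\leq\Jac\psi$ almost everywhere. So $D\psi$ is almost everywhere a similarity from $G$ to the Euclidean metric.
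\end{proof}

We now carry out the magnification.

\begin{prop}[A flat chart in the Julia set]\label{prop:chart}
Suppose that the points $x\in J(f)$ with
\[ \limsup_{r\to0}\frac{\mu(B(x,r))}{\mu(B(x,2r))}>0 \]
form a set of positive volume. Then there are a domain $\Omega\subset\R^n$ and a non-constant $G$-conformal map $\phi\colon\Omega\to M$ with $\phi(\Omega)\subset J(f)$.
\end{prop}

\begin{proof}
Among these points, choose $x$ to be a density point of $J(f)$ and a point of approximate continuity of $G$. There are $L>0$ and radii $r_j\to0$ with
\[ \mu(B(x,2r_j))\leq L\,\mu(B(x,r_j)). \]
Take Lipschitz functions $\eta_j\colon M\to[0,1]$ that equal $1$ on $B(x,r_j)$, vanish outside $B(x,3r_j/2)$, and satisfy $|\nabla\eta_j|\leq2/r_j$. Then $\|\nabla\eta_j\|_{L^n}\leq C_1$ for some constant $C_1$.

Set $\Lambda:=(C_0C_1+1)^n>1$. Since $x$ lies in the support of $\mu$, there is a least $k_j$ with $d^{k_j}\mu(B(x,r_j))\geq\Lambda$, and $k_j\geq1$. Hence
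\begin{equation}\label{eqn:scale}
 \Lambda\leq d^{k_j}\mu(B(x,r_j))\leq d^{k_j}\mu(B(x,2r_j))\leq dL\Lambda.
\end{equation}

Let $T$ be an orientation-preserving linear isometry from $\R^n$ to $(T_xM,G_x)$. Writing $|\cdot|$ for the Riemannian norm on $T_xM$, define
\[ \Omega:=\{y:|Ty|<2\},\qquad\kappa_j(y):=\exp_x(r_jTy),\qquad\phi_j:=f^{k_j}\circ\kappa_j. \]

Let $y\in\Omega$. The ball of radius $(2-|Ty|)r_j$ around $\kappa_j(y)$ lies in $B(x,2r_j)$. By the upper bound in \eqref{eqn:scale} and Proposition~\ref{prop:mass}(b), the sequence $(\phi_j)$ is equicontinuous at $y$. So, after passing to a subsequence, $\phi_j\to\phi$ locally uniformly on $\Omega$.

By the lower bound in \eqref{eqn:scale} and Proposition~\ref{prop:energy},
\[ \int_{|Ty|\leq3/2}\Jac\phi_j\geq e_{k_j}(\eta_j)^n\geq(\Lambda^{1/n}-C_0C_1)^n=1. \]
Hence $\phi$ is non-constant, by (Q2).

By \eqref{eqn:H} we have $H_{\phi_j}=H_{\kappa_j}$. These functions are uniformly bounded. They tend to $1$ in measure, because $G$ is approximately continuous at $x$. So $\phi$ is $G$-conformal by Lemma~\ref{lem:limit}.

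Finally, as $x$ is a density point of $J(f)$, every $y\in\Omega$ is a limit of points $y_j$ with $\kappa_j(y_j)\in J(f)$. Then $\phi_j(y_j)\in J(f)$, and hence $\phi(y)\in J(f)$.
\end{proof}

\begin{cor}[An entire flat chart]\label{cor:entire}
Under the assumption of Proposition~\ref{prop:chart}, there is a non-constant $G$-conformal map $\Phi\colon\R^n\to M$ with $\Phi(\R^n)\subset J(f)$.
\end{cor}

\begin{proof}
The maps $f^k\circ\phi$ are $G$-conformal and take values in $J(f)$. They do not form a normal family, since $\phi$ is a local homeomorphism at some point, and the image of that point lies in $J(f)$. Now apply (Q6), and then Lemma~\ref{lem:limit} on each ball of $\R^n$.
\end{proof}

\section{Periodicity}\label{sec:periodic}

Any two entire $G$-conformal maps differ by a M\"obius transformation. All M\"obius transformations and similarities in this section preserve orientation.

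\begin{lem}[Comparison of flat charts]\label{lem:compare}
Let $\Phi_1,\Phi_2\colon\R^n\to M$ be non-constant and $G$-conformal.
\begin{enumerate}
\item[(a)] There are $a\notin B_{\Phi_1}$ and $b\notin B_{\Phi_2}$ with $\Phi_1(a)=\Phi_2(b)$.
\item[(b)] For any such $a$ and $b$, there is a M\"obius transformation $\gamma$ with $\gamma(a)=b$ and $\Phi_1=\Phi_2\circ\gamma$ on $\R^n\setminus\{\gamma^{-1}(\infty)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds because both maps omit only finitely many points, and the sets $\Phi_i(B_{\Phi_i})$ are null.

For (b), the map $\Phi_2^{-1}\circ\Phi_1$ is defined near $a$ and takes $a$ to $b$. It is $1$-quasiregular, so by (Q3) it is the restriction of a M\"obius transformation $\gamma$. Set
\[ U:=\R^n\setminus\gamma^{-1}\bigl(B_{\Phi_2}\cup\{\infty\}\bigr). \]
We have removed a closed set of dimension at most $n-2$, so $U$ is open, connected and dense.

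Let $W$ be the set of points of $U$ near which $\Phi_1=\Phi_2\circ\gamma$. This set is open and contains $a$. Suppose that $y\in U\cap\overline W$. Then $\Phi_1(y)=\Phi_2(\gamma(y))$, and $\Phi_2$ is injective near $\gamma(y)$. Using this inverse branch, $\Phi_2^{-1}\circ\Phi_1$ is again a M\"obius transformation near $y$. It agrees with $\gamma$ on a non-empty open subset of $W$, and therefore equals $\gamma$. Thus $y\in W$. Hence $W=U$, and (b) follows by continuity.
\end{proof}

\begin{thm}[Flat charts give Latt\`es maps]\label{thm:lattes}
Suppose there is a non-constant $G$-conformal map $\Phi\colon\R^n\to M$ with $\Phi(\R^n)\subset J(f)$. Then $f$ is a Latt\`es map.
\end{thm}

\begin{proof}
Note that $f\circ\Phi$ is also $G$-conformal. Furthermore $J(f)=M$, by (Q5).

\begin{claim}
Let $\gamma$ be given by Lemma~\ref{lem:compare}, with $\Phi_2=\Phi$ and $\Phi_1\in\{\Phi,f\circ\Phi\}$. Then $\gamma$ is a similarity.
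\end{claim}

Otherwise $\gamma^{-1}(\infty)$ is a finite point, and the formula $\Phi=\Phi_1\circ\gamma^{-1}$ extends $\Phi$ to a quasiregular map $\hat\Phi\colon S^n\to M$. This map has positive degree. Applying the lemma to $f\circ\Phi$ and $\Phi$, we find a M\"obius transformation $\gamma'$ with $f\circ\hat\Phi=\hat\Phi\circ\gamma'$ on $S^n$. Comparing degrees gives $d=1$, a contradiction.

In particular, there is a similarity $A$ with
\begin{equation}\label{eqn:semiconj}
 f\circ\Phi=\Phi\circ A.
\end{equation}
Let $\Gamma$ be the group of similarities $\gamma$ with $\Phi\circ\gamma=\Phi$.

\begin{claim}
$\Gamma$ is a discrete group of isometries, and its orbits are the fibres of $\Phi$.
\end{claim}

If $\Gamma$ contained a contraction $\gamma$ with fixed point $p$, then $\Phi(y)=\lim\Phi(\gamma^k(y))=\Phi(p)$ for all $y$. So $\Gamma$ consists of isometries. It is discrete, because $\Phi$ is injective on some ball.

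Suppose that $\Phi(a)=\Phi(b)$ but $b\notin\Gamma a$. Choose open neighbourhoods $U_a$ of $a$ and $U_b$ of $b$ with $\Gamma U_a\cap U_b=\emptyset$. The open set $\Phi(U_a)\cap\Phi(U_b)$ is non-empty, so it contains a point outside $\Phi(B_\Phi)$. By Lemma~\ref{lem:compare} and Claim 1, the preimages of this point in $U_a$ and $U_b$ lie in the same orbit of $\Gamma$. This contradiction proves Claim 2.

\begin{claim}
$\Phi$ is surjective.
\end{claim}

The set $E:=M\setminus\Phi(\R^n)$ is finite, and $f^{-1}(E)\subset E$ by \eqref{eqn:semiconj}. Since $f$ is surjective, each point of $E$ has exactly one preimage, and $f$ permutes $E$.

Suppose that $p\in E$, and let $l$ be a multiple of its period. Then $f^{-l}(p)=\{p\}$, so $f^l$ has local index $d^l$ at $p$. For large $l$, the exponent $\alpha$ in (Q4) exceeds $1$. Then $p$ is an attracting fixed point of $f^l$, which contradicts $J(f)=M$. So $E$ is empty.

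By Claims 2 and 3, $\Phi$ induces a continuous open bijection $\R^n/\Gamma\to M$. Hence $\Gamma$ is cocompact, and $\Phi$ is uniformly continuous. If $A$ were not expanding, the maps $f^k\circ\Phi=\Phi\circ A^k$ would be equicontinuous, again contradicting $J(f)=M$. So $f$ is a Latt\`es map.
\end{proof}

\section{Exponents and entropy}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
If the conclusion fails, then the assumption of Proposition~\ref{prop:chart} holds. By Corollary~\ref{cor:entire} and Theorem~\ref{thm:lattes}, $f$ is a Latt\`es map.
\end{proof}

The remaining results rest on the following consequence. For $\chi>0$, set
\[ X_k(\chi):=\{x\in M: d^k\mu(B(x,e^{-\chi k}))\leq1\}. \]

\begin{lem}[Rapid decay of mass]\label{lem:decay}
Suppose that $f$ is not a Latt\`es map. Then almost every $x\in M$ has the following property: for every $\chi>0$, we have $x\in X_k(\chi)$ for all sufficiently large $k$.
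\end{lem}

\begin{proof}
If $x\notin J(f)$, then small balls around $x$ have mass zero. Otherwise we may assume that the conclusion of Theorem~\ref{thm:doubling} holds at $x$. Then, for each $N$, we have $\mu(B(x,r))\leq2^{-N}\mu(B(x,2r))$ for all small $r$. Hence $\mu(B(x,r))=O(r^N)$ as $r\to0$. It suffices to take $N>(\log d)/\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Let $x$ be as in Lemma~\ref{lem:decay}. Let $s$ be given by Proposition~\ref{prop:mass}(b), for $L=1$ and the given $\eps$. For large $k$ we have $x\in X_k(\chi/2)$ and $e^{-\chi k}\leq se^{-\chi k/2}$. This gives \eqref{eqn:slow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Suppose that $f$ is not a Latt\`es map, and fix $\chi>0$. For large $k$, Proposition~\ref{prop:mass}(a) shows that $f^k$ has energy at most $2^n$ on every ball of radius $\sigma e^{-\chi k}$ centred in $X_k(\chi)$. Taking a maximal separated subset, we can cover $X_k(\chi)$ by at most $Ce^{n\chi k}$ such balls. Therefore
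\[ \int_{X_k(\chi)}\Jac f^k\leq Ce^{n\chi k}, \]
and so
\[ \vol\bigl\{x\in X_k(\chi):\Jac f^k(x)>e^{(n+1)\chi k}\bigr\}\leq Ce^{-\chi k}. \]
By the Borel--Cantelli lemma and Lemma~\ref{lem:decay}, almost every $x$ satisfies
\[ \|Df^k(x)\|^n\leq K\Jac f^k(x)\leq Ke^{(n+1)\chi k} \]
for all large $k$. Letting $\chi\to0$ along a sequence, we obtain $\chi^+\leq0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:acip}]
We use a counting argument of Katok \cite{Katok}. Let $\nu$ be an absolutely continuous invariant probability measure. Let $\mathcal P$ be a partition of $M$ into $m$ Borel sets such that the union $\partial\mathcal P$ of their boundaries has $\nu$-measure zero. There are such partitions of arbitrarily small diameter, so it suffices to show that $h_\nu(f,\mathcal P)=0$.

Fix $\delta,\chi>0$. Choose $\eps>0$ such that the closed $\eps$-neighbourhood $V$ of $\partial\mathcal P$ satisfies $\nu(V)\leq\delta^2$. Let $Z_k$ be the set of points $x$ that satisfy \eqref{eqn:slow}, and for which at most $\delta k$ of the points $x,\dots,f^{k-1}(x)$ lie in $V$. By Theorem~\ref{thm:slow} and Markov's inequality,
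\[ \nu(M\setminus Z_k)\leq\delta+o(1). \]

Cover $Z_k$ by at most $Ce^{n\chi k}$ balls $B=B(x,e^{-\chi k})$ with $x\in Z_k$. If $j<k$ and $f^j(x)\notin V$, then the connected set $f^j(B)$ misses $\partial\mathcal P$, and so lies in a single element of $\mathcal P$. Hence $B$ meets at most $m^{\delta k}$ elements of $\mathcal P_k:=\bigvee_{j<k}f^{-j}\mathcal P$. It follows that
\[ H_\nu(\mathcal P_k)\leq\log2+\log\bigl(Ce^{n\chi k}m^{\delta k}\bigr)+(\delta+o(1))\,k\log m. \]
Thus $h_\nu(f,\mathcal P)\leq n\chi+2\delta\log m$, where $\chi$ and $\delta$ are arbitrary. This proves the first statement.

For the second, suppose that $\nu$ is equivalent to the volume on $X$, where $X=M$ or $X=J(f)$. A system of entropy zero is invertible modulo null sets \cite[Corollary 4.14.3]{Walters}. So $f$ is injective on a set $X'\subset X$ with $\vol(X\setminus X')=0$. But $X$ is completely invariant, and $f(X\setminus X')$ and $f(B_f)$ are null. Hence almost every point of $X$ has $d\geq2$ distinct preimages in $X'$, a contradiction.
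\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tce}]
Suppose that $J(f)$ has positive volume and that $f$ is not a Latt\`es map. Take $x\in J(f)$ as in Theorem~\ref{thm:slow}, and choose $\eps<\delta$ and $\chi<\log\lambda$. For large $k$, the ball $B(x,e^{-\chi k})$ lies in a component of $f^{-k}(B(f^k(x),\delta))$. Hence $e^{-\chi k}\leq C\lambda^{-k}$ for all large $k$, which is impossible.
\end{proof}

\begin{remark}
We justify the converse stated in the introduction. Let $f$ be a Latt\`es map, and let $\lambda>1$ be the ratio of $A$. The map induced by $A$ on $\R^n/\Gamma$ preserves normalised Lebesgue measure. The image of this measure under $\Phi$ is $f$-invariant and equivalent to volume. Furthermore,
\[ \Jac f^k(\Phi(y))\cdot\Jac\Phi(y)=\lambda^{nk}\Jac\Phi(A^ky) \]
almost everywhere. By Poincar\'e recurrence, $\limsup_k\Jac\Phi(A^ky)>0$ for almost every $y$. So $\chi^+\geq\log\lambda$ almost everywhere. The invariant measure has positive entropy, by the last paragraph of the proof of Corollary~\ref{cor:acip}. The rest of that proof then shows that the conclusion of Theorem~\ref{thm:slow} fails for $f$.
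\end{remark}

\end{document}
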